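\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\Fs}{\mathfrak{s}}
\newcommand{\Fp}{\mathfrak{p}}
\newcommand{\Fq}{\mathfrak{q}}
\newcommand{\hra}{\hookrightarrow}
\newcommand{\bt}{\boxtimes}

\begin{document}

\title[Submodules and Projectivity of Restrictions]{Local Root Numbers, Submodules and Projectivity of Restrictions for Orthogonal and Unitary Groups: $p$-adic tempered case}
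\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 22E50; Secondary 11F70, 11S37}
\keywords{Branching Law, Bessel Module, Bernstein Component, Projective Module, Local Root Numbers}

\begin{abstract}
Let $\pi$ be an irreducible tempered representation of a $p$-adic orthogonal or unitary group. We consider its restriction to the next smaller group and, more generally, its Bessel modules. In terms of the enhanced $L$-parameter of $\pi$, we determine all irreducible submodules, all non-zero Bernstein components, and exactly which components are projective. We also show that each non-zero component is indecomposable. This settles, for tempered representations, the question of which restrictions are projective, and gives the counterparts of the theorems of K.~Y.~Chan for general linear groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

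Let $H$ be a reductive subgroup of a reductive $p$-adic group $G$, and let $\pi$ be an irreducible smooth representation of $G$. A branching law usually describes the irreducible quotients of $\pi|_H$. Since $\pi|_H$ is seldom semisimple, such a law leaves three basic questions unanswered.
\begin{enumerate}
\item[(Q1)] Which irreducible representations of $H$ are submodules of $\pi|_H$?
\item[(Q2)] Which Bernstein components of $\pi|_H$ are non-zero, and do they decompose further?
\item[(Q3)] When is $\pi|_H$ projective?
\end{enumerate}
These questions belong to the program of D.~Prasad on homological aspects of branching (\cite{P18}, \cite{P23}). For $(\GL_{n+1},\GL_n)$, Chan and Savin proved that essentially square-integrable representations have projective restriction (\cite{CS}), and Chan then answered all three questions (\cite{Ch}).

For orthogonal and unitary groups, much is known about quotients. The local Gan-Gross-Prasad conjecture (\cite{GGP}) was proved for tempered representations by Waldspurger and Beuzart-Plessis (\cite{W}, \cite{BP}). It has been extended to generic parameters (\cite{MW}) and, recently, to relevant pairs of Arthur parameters (\cite{CCW}). Less is known about the module itself. R.~Chen (\cite{C}) proved that the higher $\Ext$-groups between tempered representations vanish, and posed (Q3) for these groups. He proved projectivity for the tempered representations \emph{of maximal derivative}, a class containing the Steinberg representation and the discrete series with irreducible parameter. Outside low rank, we know of no earlier necessary and sufficient answer to any of the three questions.

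In this paper we answer (Q1)--(Q3) for every tempered $\pi$ and in every corank. Non-tempered $\pi$ are not treated. The starting point is the method of Jiang and Zhang (\cite{JZ}). They go down the tower of Bessel modules to the first occurrence, and read off the representations that appear there from the way root numbers change with the $\mathrm{SL}_2$-part of the parameter. We apply this method over one supercuspidal support at a time, where it controls the module and not only its quotients.

\subsection{Bessel modules}
Let $F$ be a finite extension of $\mathbb{Q}_p$, and let $E$ be $F$ or a quadratic extension of $F$. Let $V$ be a non-degenerate Hermitian space over $E$ (a quadratic space if $E=F$), with full isometry group $G(V)$. Fix an anisotropic vector $v_0\in V$. The \emph{tower} consists of the spaces $W$ with
$$V=W\oplus Ev_0\oplus\BH^\ell,\qquad \ell\geq0,$$
where $\BH$ is the hyperbolic plane. We call $\ell$ the \emph{corank} of $W$. The \emph{Bessel module} $\CJ_W(\pi)$ is the twisted Jacquet module of $\pi$ with respect to the Bessel character attached to this decomposition (\cite[Section 12]{GGP}). It is a smooth representation of $G(W)$, and it equals $\pi|_{G(W)}$ when $\ell=0$.

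From now on $\pi$ is an irreducible tempered representation of $G(V)$ with $L$-parameter $M$, and $\CJ_W=\CJ_W(\pi)$. For an irreducible representation $\sigma$ of some $G(W)$ in the tower, put $m(\sigma)=\dim\Hom(\CJ_W,\sigma)$. We call $\sigma$ \emph{distinguished} if $m(\sigma)\neq0$.

Every irreducible $\sigma$ has embeddings
\begin{equation}\label{eq:word}
\sigma\hra\tau_1\times\cdots\times\tau_r\rtimes\sigma_0
\end{equation}
with all factors supercuspidal. We call $\sigma_0$ the \emph{core} of $\sigma$, the $\tau_i$ its \emph{letters}, and $\tau_1$ a \emph{leading letter}. Write $\tau^*$ for the conjugate dual of $\tau$. The core is unique, and the letters are unique up to order and $*$. The \emph{class} of $\tau$ is the set of unramified twists of $\tau$ and $\tau^*$.

A Bernstein component $\Fs$ is given by a core and a multiset of classes. Let $k_\Fs(\tau)$ be the multiplicity of the class of $\tau$ in $\Fs$. We write $\Fs'\leq\Fs$ if the cores agree and $k_{\Fs'}\leq k_\Fs$. The component containing $\sigma$ is $\Fs(\sigma)$. For a component $\Fs$ of $G(W)$, the corresponding summand of $\CJ_W$ is $\CJ_\Fs$.

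\subsection{Main results}
We use the same symbol for a supercuspidal representation $\rho$ of $\GL_d(E)$ and its parameter, so $d=\dim\rho$. Let $S_a$ be the $a$-dimensional irreducible representation of $\mathrm{SL}_2(\BC)$.

\begin{defn}\label{df:tight}
An irreducible representation of $G(W)$ with parameter $N$ is \emph{tight} if it is square-integrable and distinguished, and
$$\rho\bt S_b\subset N\ \text{ and }\ b\geq2\quad\Longrightarrow\quad\rho\bt S_{b-1}\subset M.$$
\end{defn}

Whether a tempered representation is distinguished is decided by root numbers (Theorem \ref{th:ggp}). So tightness is a condition on enhanced $L$-parameters alone.

\begin{thm}[Submodules]\label{th:sub}
An irreducible representation $\sigma$ of $G(W)$ embeds in $\CJ_W$ if and only if it is tight. In that case $\CJ_{\Fs(\sigma)}\cong\sigma$. In particular, $\sigma$ is a direct summand of $\CJ_W$ and embeds with multiplicity one.
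\end{thm}

\begin{thm}[Bernstein Components]\label{th:bc}
In the whole tower there is at most one tight representation with a given core. One has $\CJ_\Fs\neq0$ if and only if $\Fs(T)\leq\Fs$ for some tight $T$. In that case the following hold.
\begin{enumerate}
\item Over the Bernstein center, every non-zero submodule of $\CJ_\Fs$ has the same support. It is the set of supercuspidal supports of the representations $\tau_1\times\cdots\times\tau_t\rtimes T$ that lie in $\Fs$, with the $\tau_i$ supercuspidal.
\item Any two non-zero submodules of $\CJ_\Fs$ have non-zero intersection. In particular, $\CJ_\Fs$ is indecomposable.
\end{enumerate}
\end{thm}

It follows that at the first occurrence index the Bessel module itself is a multiplicity-free direct sum of square-integrable representations. In \cite[Theorem 1.5]{JZ} this was proved for a certain quotient of it.

To answer (Q3) we need one more invariant. Let $\sigma_0$ be a supercuspidal representation in the tower, and let $\rho$ be a unitary supercuspidal representation of a general linear group. Let $m_a$ be the multiplicity of $\rho\bt S_a$ in $M$, with $m_0=0$. Call $\rho\bt S_a$ \emph{good} for $M$ if it is conjugate self-dual of the same sign as $M$. If $\rho\cong\rho^*$, let $x\geq0$ be the point where $\rho|\det|^x\rtimes\sigma_0$ reduces; it is read off from the parameter of $\sigma_0$ by (L4) below. For each $a$ with $m_a>0$, put
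\begin{equation}\label{eq:cost}
c_a=\begin{cases}
a+1&\text{if $\rho\bt S_a$ is not good,}\\
a+1&\text{if it is good, $a\leq2x$ and $m_a\geq2$,}\\
\infty&\text{if it is good, $a\leq2x$ and $m_a=1$,}\\
\frac a2-x+1&\text{if it is good, $a>2x$ and $m_{2x}=0$,}\\
\frac a2+x+1&\text{if it is good, $a>2x$ and $m_{2x}>0$.}
\end{cases}
\end{equation}
Define $c(\rho,\sigma_0)=\min_ac_a$, the minimum over the empty set being $\infty$.

\begin{thm}[Projectivity]\label{th:proj}
Let $\Fs$ have core $\sigma_0$, and assume that $\CJ_\Fs\neq0$. Then $\CJ_\Fs$ is projective if and only if $\sigma_0$ is distinguished and
$$k_\Fs(\rho)<c(\rho,\sigma_0)\quad\text{for every unitary supercuspidal }\rho.$$
\end{thm}

Since any component can be enlarged by adding characters of $\GL_1$, Theorems \ref{th:bc} and \ref{th:proj} give the classification of projective restrictions.

\begin{cor}\label{cor:proj}
The module $\CJ_W$ is projective if and only if the following holds for every space $W_0$ in the tower with $\dim W_0\leq\dim W$: each tight representation $T$ of $G(W_0)$ is supercuspidal, and
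$$2\,c(\rho,T)\dim\rho>\dim W-\dim W_0\quad\text{for every unitary supercuspidal }\rho.$$
In particular, for $\dim W=\dim V-1$ this decides whether $\pi|_{G(W)}$ is projective.
\end{cor}

Projectivity is not affected by passing to a subgroup of index two. So the corollary also decides the question for special orthogonal groups.

\subsection{Outline of the proofs and of the paper}
Section \ref{sec:ggp} lists the known results that we use. The main ones are the local Langlands correspondence, M\oe glin's description of Jacquet modules of discrete series, and the tempered Gan-Gross-Prasad theorem.

Section \ref{sec:root} shows that each letter $\rho|\det|^{\pm a/2}$ changes the root number attached to $\rho\bt S_a$ by a sign. This is a reformulation, through $\gamma$-factors, of the calculation in \cite[Lemmas 4.2 and 4.7]{JZ}. Section \ref{sec:jac} filters the Jacquet modules of $\CJ_W$. The filtration is that of Bernstein and Zelevinsky (\cite{BZ}); its use in branching problems is standard (\cite{MW}, \cite{P18}, \cite{CS}, \cite{C}). Changing the corank with an auxiliary supercuspidal representation is an idea of \cite[Section 15]{GGP}.

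In Section \ref{sec:sub} the root numbers show that a tight representation is the smallest distinguished representation with its core. It is therefore an isolated point of the support, and this leads to Theorems \ref{th:sub} and \ref{th:bc}.

Theorem \ref{th:proj} is proved in Section \ref{sec:proj}. If the core is distinguished, then $\CJ_\Fs$ is torsion-free, and its reflexive hull is projective. We then bound from below the size of an irreducible quotient of the hull that vanishes on $\CJ_\Fs$. Bounds on extreme exponents were used for a similar purpose in \cite{CS} and \cite{C}. Here the root numbers make the bound sharp. Section \ref{sec:ex} contains examples.

\section{Known Results on Parameters and Multiplicities}\label{sec:ggp}

\subsection{Induced representations}
We write $\nu=|\det|_E$, and use $\times$ and $\rtimes$ for normalized induction. If $W=W_k\oplus\BH^k$, then $r_k$ is the normalized Jacquet functor from $G(W)$ to $\GL_k(E)\times G(W_k)$. For even orthogonal groups we follow the conventions of \cite{MT}; in particular, the split $\mathrm{O}(2)$ has no supercuspidal or square-integrable representations. With these conventions, Bernstein's theory (\cite{R}), Casselman's criterion and the Langlands classification hold as for connected groups.

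The symbol $\rho$ always denotes a unitary supercuspidal representation. The \emph{segment} $\Delta=[c,y]_\rho$ is the irreducible submodule of $\rho\nu^y\times\rho\nu^{y-1}\times\cdots\times\rho\nu^c$. It has $|\Delta|=y-c+1$ letters. We identify $\rho\bt S_a$ with $[\frac{1-a}2,\frac{a-1}2]_\rho$. The \emph{exponent} $e(Z)$ of an irreducible representation $Z$ of $\GL_k(E)$ is the real number for which $Z\nu^{-e(Z)}$ has unitary central character.

Let $\Gamma_k$ be the compactly induced Gelfand-Graev representation of $\GL_k(E)$, and put $w(Z)=\dim\Hom(\Gamma_k,Z)\in\{0,1\}$. The \emph{generic} $Z$, those with $w(Z)=1$, are the products of pairwise unlinked segments, taken in any order. There is exactly one with each supercuspidal support (\cite{Z}).

We often use the following remark. If an irreducible $\sigma$ embeds in $\Pi\rtimes\Sigma$, with $\Pi$ and $\Sigma$ of finite length, then it embeds in $Z\rtimes\sigma'$ for some irreducible subquotients $Z$ of $\Pi$ and $\sigma'$ of $\Sigma$.

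The Langlands classification gives $\sigma\hra\Delta_1^*\times\cdots\times\Delta_t^*\rtimes\sigma_{\rm t}$, with $e(\Delta_1)\geq\cdots\geq e(\Delta_t)>0$ and $\sigma_{\rm t}$ tempered. We call the $\Delta_i$ the \emph{Langlands segments} of $\sigma$, and $\sigma_{\rm t}$ its \emph{tempered part}. Let $\sigma_0$ be supercuspidal and $e(\Delta)>0$. The Langlands quotient $L(\Delta,\sigma_0)$ of $\Delta\rtimes\sigma_0$ occurs in it once, and embeds in $\Delta^*\rtimes\sigma_0$. By the geometric lemma, all $\GL$-factors in the Jacquet modules of $\Delta\rtimes\sigma_0$ have exponent $>-e(\Delta)$, except for a single term $\Delta^*\otimes\sigma_0$. Hence
\begin{equation}\label{eq:exp}
\begin{gathered}
\text{the Langlands segments of any other irreducible subquotient}\\
\text{of $\Delta\rtimes\sigma_0$ have exponent $<e(\Delta)$.}
\end{gathered}
\end{equation}

\subsection{Bernstein components}
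Let $\Fs$ be the component of $\rho_1\times\cdots\times\rho_r\rtimes\sigma_0$. The Bernstein component of $\rho_1\otimes\cdots\otimes\rho_r\otimes\sigma_0$ for the Levi subgroup is equivalent to the category of modules over $A=\BC[X_1^{\pm1},\dots,X_r^{\pm1}]$. For a representation $\Pi$ in $\Fs$, let $\Pi(\rho_1,\dots,\rho_r;\sigma_0)$ be the $A$-module given by this component of the Jacquet module. By second adjointness, this functor is represented by a finitely generated projective object.

The center $\CZ_\Fs$ of $\Fs$ is the ring of invariants of a finite group acting on $A$. So it is a normal domain, and $A$ is finite over it. The support over $\CZ_\Fs$ of a finitely generated $\Pi$ is closed, and each of its points is the supercuspidal support of an irreducible quotient of $\Pi$.

The next criterion is well known.

\begin{lem}\label{lm:crit}
A finitely generated $\Pi$ in $\Fs$ is projective if and only if all the $A$-modules $\Pi(\rho_1,\dots,\rho_r;\sigma_0)$ are projective.
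\end{lem}
\begin{proof}
Jacquet functors have exact right adjoints, so they preserve projectives. Conversely, suppose that $\Pi$ is not projective. By \cite[Appendix]{CS}, $\Ext^i(\Pi,\sigma)\neq0$ for some $i>0$ and some irreducible $\sigma$. The global dimension is finite, so we may take $i$ maximal. Then $\Ext^i(\Pi,-)$ is right exact in finite length. Write $\sigma$ as a quotient of a representation $I$ induced from a supercuspidal one. Then $\Ext^i(\Pi,I)\neq0$, and Frobenius reciprocity shows that one of the $A$-modules is not projective.
\end{proof}

\begin{lem}\label{lm:fl}
Let $\Pi$ in $\Fs$ be finitely generated. If the leading letters of all its irreducible subquotients lie in a finite set $Y$, then $\Pi$ has finite length.
\end{lem}
\begin{proof}
Take an embedding \eqref{eq:word} of a subquotient. We claim that all $\tau_i$ lie in $Y\nu^{\BZ}$. Otherwise the first one that does not is unlinked with its predecessors, so it can be moved to the front, which is absurd. Thus the support of $\Pi$ is countable. Being closed, it is finite.
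\end{proof}

\subsection{The local Langlands correspondence}
We use the correspondence for tempered representations (\cite{A}, \cite{Mok}, \cite{KMSW}, \cite{AG}, \cite{CZ}, \cite{I}) and its relation to Jacquet modules (\cite{MT}, \cite{M}, \cite{X}, \cite{At}). For a representation $N$ of $W_E\times\mathrm{SL}_2(\BC)$, let $\inf(N)$ be its pull-back along $w\mapsto(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2}))$. A bounded $N$ is determined by $\inf(N)$.

\begin{enumerate}
\item[(L1)] An irreducible tempered $\sigma$ is determined by its parameter $N$, by signs $\eta_\sigma(\delta)$ indexed by the good irreducible summands $\delta$ of $N$, and, for odd orthogonal groups, by its central sign $\omega_\sigma(-1)$. It is square-integrable if and only if $N$ is a multiplicity-free sum of good summands. If $N=\delta\oplus N_1\oplus\delta^*$ with $\delta$ irreducible, then $\sigma\hra\delta\rtimes\sigma_1$, where $\sigma_1$ is tempered with parameter $N_1$ and $\eta_{\sigma_1}$ is the restriction of $\eta_\sigma$.
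\item[(L2)] If a tempered $\sigma$ has letters $\tau_i$ and its core has parameter $N_0$, then $\inf(N)=\inf(N_0)\oplus\bigoplus_i(\tau_i\oplus\tau_i^*)$.
\item[(L3)] Let $\sigma$ be square-integrable. By convention, $\rho\bt S_0$ occurs in $N$ with sign $+1$. The leading letters of $\sigma$ are the $\rho\nu^{(b-1)/2}$, with $b\geq2$ and $\rho\bt S_b\subset N$, such that $\rho\bt S_{b-2}$ either does not occur in $N$ or has the same sign as $\rho\bt S_b$. In particular, if $\sigma$ is supercuspidal, then each $\rho\bt S_b\subset N$ with $b\geq2$ is accompanied by $\rho\bt S_{b-2}$ with the opposite sign.
\item[(L4)] Let $\sigma_0$ be supercuspidal with parameter $N_0$. For $s\geq0$, the representation $\rho\nu^{\pm s}\rtimes\sigma_0$ is irreducible unless $\rho\cong\rho^*$ and $s=x$. Here $2x-1$ is the largest $b$ with $\rho\bt S_b\subset N_0$. If there is no such $b$, then $x=0$ or $\frac12$ according as $\rho$ is good for $N_0$ or not.

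If $x>0$, then $\rho\nu^x\rtimes\sigma_0$ has length two. Its submodule $\sigma_0^+$ is square-integrable, and its enhanced parameter is obtained by replacing $\rho\bt S_{2x-1}$ by $\rho\bt S_{2x+1}$ with the same sign. For $y\in x+\BZ_{>0}$, both $[x,y]_\rho\rtimes\sigma_0$ and $[-x,y]_\rho\rtimes\sigma_0$ are reducible.
\end{enumerate}

By (L1), $\pi\hra\delta_1\times\cdots\times\delta_t\rtimes\pi_{\rm d}$. Here $\pi_{\rm d}$ is square-integrable, and its parameter is the sum of the good summands of odd multiplicity in $M$. A leading letter of $\pi$ is a leading letter of $\pi_{\rm d}$, or the top letter of some $\delta_i$ or $\delta_i^*$. Hence
\begin{equation}\label{eq:lead}
\text{every leading letter of $\pi$ is of the form $\rho\nu^{(a-1)/2}$ with $\rho\bt S_a\subset M$.}
\end{equation}

\subsection{The Gan-Gross-Prasad theorem}
Fix a non-trivial additive character $\psi$ of $E$, trivial on $F$ if $E\neq F$, and write $\varepsilon(\cdot)=\varepsilon(\frac12,\cdot,\psi)$. Let $\sigma$ be tempered with parameter $N$, and let $\delta$ be conjugate self-dual of sign opposite to that of $N$. Put $\CE(\delta,\sigma)=\varepsilon(\delta\otimes N^\vee)\,\kappa$, where
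$$\kappa=\begin{cases}
1&\text{if $E\neq F$,}\\
\det N(-1)^{\dim\delta/2}&\text{if $E=F$ and $N$ is orthogonal,}\\
\omega_\sigma(-1)^{\dim\delta}\det\delta(-1)^{\dim N/2}&\text{if $E=F$ and $N$ is symplectic.}
\end{cases}$$
We also put $\CE(\rho\bt S_0,\sigma)=1$.

\begin{thm}[\cite{AGRS}, \cite{GGP}, \cite{W}, \cite{BP}, \cite{AG}]\label{th:ggp}
One has $m(\sigma)\leq1$ for every irreducible $\sigma$. A tempered $\sigma$ with parameter $N$ is distinguished if and only if
$$\eta_\pi(\delta)=\CE(\delta,\sigma)\quad\text{and}\quad\eta_\sigma(\delta')=\CE(\delta',\pi)$$
for all good summands $\delta$ of $M$ and $\delta'$ of $N$.
\end{thm}

Here the signs $\eta$ are normalized in a way that depends only on the Witt classes of $V$ and $W$. We allow the normalization to include a factor $u^{\dim\delta}$ with $u=\pm1$ fixed. Such a factor cancels in all the comparisons below.

\section{Local Root Numbers along a Supercuspidal Support}\label{sec:root}

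\begin{lem}\label{lm:gamma}
Let $\Phi$, $N$ and $N'$ be bounded and conjugate self-dual. Suppose that $\inf(N)=\inf(N')\oplus\Lambda\oplus\Lambda^*$ for a representation $\Lambda$ of $W_E$. Then
$$\varepsilon(\Phi\otimes N^\vee)=(-1)^n\,u\,\varepsilon(\Phi\otimes N'^\vee).$$
Here $u=\det(\Phi\otimes\Lambda)(-1)$ if $E=F$, and $u=1$ otherwise. The integer $n$ counts, with multiplicity, the pairs of irreducible summands $\rho\bt S_a\subset\Phi$ and $\tau\subset\Lambda$ with $\tau\cong\rho\nu^{\pm a/2}$.
\end{lem}
\begin{proof}
The factor $\gamma(s,\cdot,\psi)$ is multiplicative and depends only on $\inf(\cdot)$. For a bounded conjugate self-dual representation, its value at $s=\frac12$ is the root number. Put $X=\Phi\otimes\Lambda^\vee$. The quotient of the two root numbers is then the value at $\frac12$ of
$$\gamma(s,X,\psi)\,\gamma(s,X^*,\psi)=u\,\frac{\gamma(s,X,\psi)}{\gamma(1-s,X,\psi)}.$$
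This value is $u(-1)^o$, where $o$ is the order of $\gamma(s,X,\psi)$ at $\frac12$. Up to an entire function without zeros,
$$\gamma(s,(\rho\bt S_a)\otimes\tau^\vee,\psi)=\frac{L(1-s+\frac{a-1}2,\rho^\vee\otimes\tau)}{L(s+\frac{a-1}2,\rho\otimes\tau^\vee)}.$$
At $\frac12$ this has a simple zero if $\tau\cong\rho\nu^{a/2}$ and a simple pole if $\tau\cong\rho\nu^{-a/2}$. It has order zero otherwise. So $o\equiv n\pmod2$.
\end{proof}

The next lemma applies to tempered representations of any of our groups, and in particular to $\pi$.

\begin{lem}\label{lm:sign}
Let $\sigma$ be tempered with parameter $N$, and let $\rho\bt S_a$ be conjugate self-dual of sign opposite to that of $N$.
\begin{enumerate}
\item Suppose that $\sigma$ is a subquotient of $\tau_1\times\cdots\times\tau_r\rtimes\sigma'$, with $\sigma'$ tempered and the $\tau_i$ supercuspidal. Then $\CE(\rho\bt S_a,\sigma)=(-1)^n\CE(\rho\bt S_a,\sigma')$, where $n$ is the number of $i$ with $\tau_i\cong\rho\nu^{\pm a/2}$.
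\item If $a\geq2$, then $\CE(\rho\bt S_a,\sigma)\CE(\rho\bt S_{a-2},\sigma)=(-1)^n$, where $n$ is the multiplicity of $\rho\bt S_{a-1}$ in $N$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), use (L2) and Lemma \ref{lm:gamma} with $\Phi=\rho\bt S_a$ and $\Lambda=\bigoplus\tau_i$. In passing from $\sigma'$ to $\sigma$, the determinant of the parameter is unchanged, half its dimension grows by $\dim\Lambda$, and the central sign is multiplied by $\det\Lambda(-1)$. So the change in $\kappa$ cancels $u$.

For (2), put $U=\rho\bt S_a\oplus\rho\bt S_{a-2}$. Then $\inf(U)=\Lambda\oplus\Lambda^*$, where $\Lambda$ is the sum of the $\rho\nu^z$ with $z=\frac{3-a}2,\frac{5-a}2,\dots,\frac{a-1}2$. Apply Lemma \ref{lm:gamma} with $\Phi=N$ to the pair $(U,0)$. A summand $\rho\bt S_b$ of $N$ contributes $1$ to $n$ if $b=a-1$, and an even number otherwise. Since $\dim U$ is even, $\varepsilon(N\otimes U^\vee)=\varepsilon(U\otimes N^\vee)$. The two factors $\kappa$ again cancel $u$.
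\end{proof}

Combining Lemma \ref{lm:sign}(1) with Theorem \ref{th:ggp} gives the following.

\begin{cor}\label{cor:par}
Let $\sigma$ and $\sigma'$ be tempered and distinguished, with the same core. Let $\rho\bt S_a$ be a good summand of $M$. Then the numbers of letters $\rho\nu^{\pm a/2}$ of $\sigma$ and of $\sigma'$ have the same parity.
\end{cor}

\section{Jacquet Modules of Bessel Modules}\label{sec:jac}

Write $V=V_j\oplus\BH^j$. The Jacquet module $r_j(\pi)$ is a representation of finite length of $\GL_j(E)\times G(V_j)$. We apply Bessel functors to it through the second factor.

\begin{prop}\label{pp:fil}
In each Bernstein component of $\GL_k(E)$, the module $r_k(\CJ_W)$ has a filtration $R_0\subset R_1\subset\cdots\subset R_k=r_k(\CJ_W)$ whose terms are the components of
$$R_0\cong\Gamma_k\otimes\CJ_{W_k},\qquad R_j/R_{j-1}\cong\bigl(\nu^{1/2}\CJ_{W_k}(r_j(\pi))\bigr)\times\Gamma_{k-j}.$$
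Here $\times$ is induction from $\GL_j\times\GL_{k-j}$ to $\GL_k$.
\end{prop}
\begin{proof}
Assume first that $\ell=0$. Let $X\subset W$ be totally isotropic of dimension $k$. Let $U\supset U'$ be the unipotent radicals of its stabilizers in $G(V)$ and $G(W)$. Then $U'$ is normal in $U$, and $U/U'\cong\Hom(Ev_0,X)$. So the coinvariants $\pi_{U'}$ form a representation of $P_{k+1}\times G(W_k)$, where $P_{k+1}=\GL_k(E)\ltimes E^k$ is the mirabolic group.

Consider its Bernstein-Zelevinsky filtration (\cite[3.5]{BZ}). For $0\leq j\leq k$, the derivative that is a representation of $\GL_j(E)$ is the Bessel module $\CJ_{W_k}$ of the unnormalized Jacquet module of $\pi$ along $\GL_j\times G(V_j)$. On restriction to $\GL_k(E)$, the corresponding graded piece is parabolically induced from this derivative and $\Gamma_{k-j}$. Put $\epsilon=1$ if $E=F$, and $\epsilon=0$ otherwise. Normalizing the three functors involved twists the $\GL_j$-factor by $\nu$ to the power
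$$\tfrac12(\dim V-j-\epsilon)-\tfrac12(k-j)-\tfrac12(\dim W-k-\epsilon)=\tfrac12.$$
This proves the proposition for $\ell=0$.

Now let $\ell>0$, and put $W'=W\oplus\BH^\ell$, which has corank $0$. Choose a unitary supercuspidal $\tau$ of $\GL_\ell(E)$ whose class occurs neither among the letters of $\pi$ nor in the given component of $\GL_k(E)$. Write $[\tau]$ for its Bernstein component. The first case gives
\begin{equation}\label{eq:stab}
r_\ell(\CJ_{W'})^{[\tau]}\cong\Gamma_\ell^{[\tau]}\otimes\CJ_W.
\end{equation}
Take the filtration of $r_{\ell+k}(\CJ_{W'})$. Apply to it the Jacquet functor to $\GL_\ell\times\GL_k$, and project to $[\tau]$ and the given component. The Jacquet module of $\Gamma_{a+b}$ is $\Gamma_a\otimes\Gamma_b$ (\cite{BH}). So, by the geometric lemma and \eqref{eq:stab}, we obtain a filtration of $\Gamma_\ell^{[\tau]}\otimes r_k(\CJ_W)$ whose graded pieces are $\Gamma_\ell^{[\tau]}$ tensored with the asserted ones. The module $\Gamma_\ell^{[\tau]}$ corresponds to the free $\BC[X^{\pm1}]$-module of rank one. All graded pieces are thus free over this ring, and it remains to specialize at $X=1$.
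\end{proof}

Let $Y$ be the finite set of all $\tau\nu^{1/2}$, where $\tau$ is a leading letter of $\pi$. In a supercuspidal component $[\rho]$ of $\GL_d(E)$ only the two extreme pieces survive, and we get
\begin{equation}\label{eq:ses}
0\to\Gamma_d^{[\rho]}\otimes\CJ_{W_d}\to r_d(\CJ_W)^{[\rho]}\to\bigl(\nu^{1/2}\CJ_{W_d}(r_d(\pi))\bigr)^{[\rho]}\to0.
\end{equation}
As a $\BC[X^{\pm1}]$-module, the last term is supported in $Y$. Each $\CJ_\Fs$ is finitely generated; this follows by induction from \eqref{eq:ses}, and is known (\cite{AAG}, \cite[Lemma 3.1]{JZ}).

\begin{lem}\label{lm:cons}
\begin{enumerate}
\item Let $Z$ and $\sigma'$ be irreducible representations of $\GL_k(E)$ and $G(W_k)$. For all $s\in\BC$ outside a countable set,
$$\dim\Hom(\CJ_W,Z\nu^s\rtimes\sigma')=w(Z)\,m(\sigma').$$
\item The tempered part of a distinguished representation is distinguished.
\item A submodule of finite length of $\CJ_W$ is a direct sum of square-integrable representations, whose leading letters lie in $Y$.
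\end{enumerate}
\end{lem}
\begin{proof}
(1) Suppose that the supercuspidal support of $Z\nu^s$ avoids the $\nu^{1/2}$-twists of the letters of $\pi$ and of their conjugate duals. Then the Bernstein center of $\GL_k(E)$ separates $Z\nu^s$ from all the pieces $R_j/R_{j-1}$ with $j\geq1$. So only $R_0$ contributes.

(2) Let $\sigma\hra\Delta\rtimes\sigma'$ be distinguished, where $e(\Delta)<0$. By Casselman's criterion, the $\GL_j$-constituents of $\nu^{1/2}r_j(\pi)$ have exponent $\geq\frac12$. By second adjointness, a non-zero map $R_j/R_{j-1}\to\Delta\otimes\sigma'$ would identify one of them with a lower part of the segment $\Delta$, which has negative exponent. So a non-zero map $r_k(\CJ_W)\to\Delta\otimes\sigma'$ is non-zero on $R_0$, and $\sigma'$ is distinguished. Now argue by induction on the number of Langlands segments. (This is part of \cite[Proposition 1.3]{MW}.)

(3) Let $\Pi$ be such a submodule, and let $z$ be a uniformizer in the center of $\GL_k(E)$. For $m\geq1$, the center of $\GL_m(E)$ has no non-zero finite vector in $\Gamma_m$, since the functions in $\Gamma_m$ have compact support modulo a unipotent group. On the other hand, the center of $\GL_j(E)$ acts locally finitely on $r_j(\pi)$. So $R_{k-1}$ has no non-zero $z$-finite vector, and $r_k(\Pi)$ embeds in $R_k/R_{k-1}$.

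This gives the statement on leading letters. It also shows that all exponents of $r_k(\Pi)$ are $\geq\frac12$, for every $k\geq1$. By Casselman's criterion the matrix coefficients of $\Pi$ are square-integrable. Hence $\Pi$ is unitarizable, and so semisimple.
\end{proof}

\section{Proof of Theorems \ref{th:sub} and \ref{th:bc}}\label{sec:sub}

\begin{prop}\label{pp:tight}
Every irreducible submodule $\sigma$ of $\CJ_W$ is tight.
\end{prop}
\begin{proof}
By Lemma \ref{lm:cons}(3), $\sigma$ is square-integrable. To see that it is distinguished, it is enough to find a non-zero invariant sesquilinear form on $\CJ_W\times\sigma$. If $\ell=0$, we take the inner product of $\pi$.

If $\ell>0$, choose $W'$ and $\tau$ as in \eqref{eq:stab}. Then $\Gamma_\ell^{[\tau]}\otimes\sigma$ embeds in $r_\ell(\pi|_{G(W')})$. Second adjointness gives a non-zero $G(W')$-map $f\colon\Gamma_\ell^{[\tau^*]}\rtimes\sigma\to\pi$. The form $\langle v,f(u)\rangle$ is invariant and non-zero. By Frobenius reciprocity and \eqref{eq:stab} for $\tau^*$, it gives a non-zero invariant sesquilinear form on
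$$(\Gamma_\ell^{[\tau^*]}\otimes\CJ_W)\times(\Gamma_\ell^{[\tau^*]}\otimes\sigma).$$
Fixing suitable vectors in the two factors $\Gamma_\ell^{[\tau^*]}$, we get the required form.

Let $N$ be the parameter of $\sigma$. Suppose that $\rho\bt S_b\subset N$ with $b\geq2$, but $\rho\bt S_{b-1}\not\subset M$. If $\rho\bt S_{b-2}$ occurs in $N$, then it has the same sign as $\rho\bt S_b$, by Theorem \ref{th:ggp} and Lemma \ref{lm:sign}(2). In either case (L3) shows that $\rho\nu^{(b-1)/2}$ is a leading letter of $\sigma$, so it lies in $Y$. Then $\rho\bt S_{b-1}\subset M$ by \eqref{eq:lead}, a contradiction.
\end{proof}

\begin{lem}[Minimality]\label{lm:min}
Let $T$ be tight with parameter $N$. Let $\sigma$ be tempered and distinguished, with parameter $N'$ and the same core as $T$. Then $\inf(N)\subset\inf(N')$. If $\dim N=\dim N'$, then $\sigma\cong T$.
\end{lem}
\begin{proof}
Fix $\rho$, which we may take conjugate self-dual since $N$ is discrete. For $y\in\frac12\BZ_{\geq0}$, let $\lambda(y)$ and $\lambda'(y)$ be the multiplicities of $\rho\nu^{y}$ in $\inf(N)$ and $\inf(N')$. These are also the multiplicities of $\rho\nu^{-y}$. The difference $\lambda(y)-\lambda(y+1)$ is the multiplicity of $\rho\bt S_{2y+1}$ in $N$, and likewise for $N'$.

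Suppose that $\lambda(y)>\lambda'(y)$ for some $y$, and take $y$ maximal. Since $N$ is multiplicity-free,
$$\lambda(y+1)\leq\lambda'(y+1)\leq\lambda'(y)<\lambda(y)\leq\lambda(y+1)+1.$$
So $\lambda(y)=\lambda'(y)+1$ and $\rho\bt S_{2y+1}\subset N$. By (L2), $\lambda(0)\equiv\lambda'(0)\pmod2$, so $y>0$. Since $T$ is tight, $\rho\bt S_{2y}$ is a summand of $M$, and it is good. By (L2), the numbers of letters $\rho\nu^{\pm y}$ of $T$ and $\sigma$ differ by one. This contradicts Corollary \ref{cor:par}.

If the dimensions agree, then $N=N'$. So $\sigma$ and $T$ have the same letters, and hence the same central character. By Theorem \ref{th:ggp}, $\eta_\sigma=\eta_T$. Thus $\sigma\cong T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sub}]
Necessity is Proposition \ref{pp:tight}. Let $T$ be tight, and let $\sigma$ be an irreducible quotient of $\CJ_{\Fs(T)}$. Its tempered part is distinguished, has the same core as $T$, and lives on a space no larger than that of $T$. By Lemma \ref{lm:min}, $\sigma\cong T$. So the support of $\CJ_{\Fs(T)}$ is one point, and this module has finite length. It is semisimple by Lemma \ref{lm:cons}(3). Its only irreducible quotient is $T$, and $m(T)=1$. Hence it is isomorphic to $T$.
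\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bc}]
The uniqueness of the tight representation with a given core follows from Lemma \ref{lm:min}. If $\Fs(T)\leq\Fs$, then $\CJ_\Fs\neq0$ by repeated use of the first term of \eqref{eq:ses}.

Conversely, let $\CJ_\Fs\neq0$, and choose $\Fs'\leq\Fs$ minimal with $\CJ_{\Fs'}\neq0$. Then \eqref{eq:ses} shows that all leading letters of subquotients of $\CJ_{\Fs'}$ lie in $Y$. By Lemma \ref{lm:fl}, $\CJ_{\Fs'}$ has finite length. By Proposition \ref{pp:tight} it contains a tight $T$, and $\Fs(T)=\Fs'\leq\Fs$.

(1) The set in the statement is closed and irreducible. Let $\Fp_\Fs\subset\CZ_\Fs$ be its prime ideal. By Lemmas \ref{lm:cons}(2) and \ref{lm:min}, the letters of any irreducible quotient of $\CJ_\Fs$ include those of $T$. So the support of $\CJ_\Fs$ is contained in this set. It therefore suffices to show that $\Fp_\Fs$ is the only associated prime of $\CJ_\Fs$. We use induction on the number of letters; the case $\Fs=\Fs(T)$ is Theorem \ref{th:sub}.

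Let $\Fs\neq\Fs(T)$, let $\Fq$ be an associated prime, and let $\Pi$ be the submodule killed by $\Fq$. We know that $\Fq\supset\Fp_\Fs$. There is no tight representation in $\Fs$, so $\Pi$ does not have finite length. By Lemma \ref{lm:fl} and \eqref{eq:ses}, there is a $\rho$ such that $r_d(\Pi)$ meets $\Gamma_d^{[\rho]}\otimes\CJ_{\Fs'}$ non-trivially. Here $\Fs'$ is obtained from $\Fs$ by removing the class of $\rho$ once. By induction, the only associated prime of this module over $\CZ_{\Fs'}[X^{\pm1}]$ is $\Fp_{\Fs'}[X^{\pm1}]$. The inverse image of this ideal in $\CZ_\Fs$ is $\Fp_\Fs$. Hence $\Fq\subset\Fp_\Fs$.

(2) Choose $\tau_1,\dots,\tau_t$ as in (1) and in general position. By this we mean that the sets $\tau_i\nu^\BZ$ and $\tau_i^*\nu^\BZ$ are pairwise disjoint, and contain no element of $Y$ and no letter of $T$, up to $*$. For a submodule $\Pi$ of $\CJ_\Fs$, take its Jacquet module in the component of $\tau_1\otimes\cdots\otimes\tau_t\otimes T$, and localize at the point $(\tau_1,\dots,\tau_t)$. This defines an exact functor $\Psi$. By \eqref{eq:ses} and Theorem \ref{th:sub}, $\Psi(\CJ_\Fs)\cong B\otimes T$, where $B$ is a localization of $\BC[X_1^{\pm1},\dots,X_t^{\pm1}]$.

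By (1), a non-zero $\Pi$ has an irreducible subquotient whose letters are the $\tau_i$ and those of $T$, up to $*$. In an embedding \eqref{eq:word} of it, a letter $\tau_i$ or $\tau_i^*$ commutes with all the other letters, and $\tau_i\rtimes\sigma_0\cong\tau_i^*\rtimes\sigma_0$. So we can arrange that the embedding begins with $\tau_1,\dots,\tau_t$. Hence $\Psi(\Pi)\neq0$.

The submodules of $B\otimes T$ are the $I\otimes T$, with $I$ an ideal of the domain $B$. So any two non-zero ones meet. Since $\Psi$ is exact, (2) follows.
\end{proof}

\section{Proof of Theorem \ref{th:proj}}\label{sec:proj}

Projective objects of $\Fs$ are torsion-free over $\CZ_\Fs$. If $\CJ_\Fs\neq0$ and $\sigma_0$ is not distinguished, then the tight $T$ with core $\sigma_0$ is not supercuspidal. In that case $\CJ_\Fs$ is a torsion module by Theorem \ref{th:bc}(1), so it is not projective.

For the rest of this section we assume that $\sigma_0$ is distinguished. Being supercuspidal, it is then a submodule, so $T=\sigma_0$. By Theorem \ref{th:bc}(1), $\CJ_\Fs$ is torsion-free for every $\Fs$ with core $\sigma_0$. Let $N_0$ be the parameter of $\sigma_0$.

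\subsection{The reflexive hull}
Let $P_\Fs$ be the intersection, inside $\CJ_\Fs\otimes\mathrm{Frac}(\CZ_\Fs)$, of the localizations of $\CJ_\Fs$ at the height one primes of $\CZ_\Fs$. It is a finitely generated smooth representation containing $\CJ_\Fs$.

\begin{lem}\label{lm:hull}
\begin{enumerate}
\item $P_\Fs$ is projective, and $\CJ_\Fs$ is projective if and only if $\CJ_\Fs=P_\Fs$. This holds if $\Fs$ has at most one letter.
\item If $\CJ_\Fs$ is projective, then so is $\CJ_{\Fs'}$ for every $\Fs'\leq\Fs$.
\item Assume that $\CJ_{\Fs'}$ is projective for all $\Fs'\leq\Fs$ with $\Fs'\neq\Fs$. Then the leading letters of all irreducible subquotients of $P_\Fs/\CJ_\Fs$ lie in $Y$. Moreover, let $Z$ be an irreducible representation of $\GL_k(E)$ with $k\geq1$, and let $\sigma'$ be irreducible with $Z\rtimes\sigma'$ in $\Fs$. Then
\begin{equation}\label{eq:P}
\dim\Hom(P_\Fs,Z\rtimes\sigma')=w(Z)\,m(\sigma').
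\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
Put $D=\CJ_\Fs(\rho_1,\dots,\rho_r;\sigma_0)$. It is a finitely generated torsion-free $A$-module. By \eqref{eq:ses}, after localizing $X_1$ away from $Y$,
\begin{equation}\label{eq:loc}
D\cong\BC[X_1^{\pm1}]\otimes D',\qquad D'=\CJ_{\Fs'}(\rho_2,\dots,\rho_r;\sigma_0),
\end{equation}
where $\Fs'$ is obtained from $\Fs$ by removing the class of $\rho_1$ once. By induction, $D$ has rank one.

(1) The functor $\Pi\mapsto\Pi(\rho_1,\dots,\rho_r;\sigma_0)$ commutes with localizations and intersections. Also $A$ is finite over $\CZ_\Fs$, and both rings are normal. So $P_\Fs(\rho_1,\dots,\rho_r;\sigma_0)$ is the reflexive hull $D^{**}$ of $D$ over $A$. A reflexive module of rank one over the factorial ring $A$ is free. If $r\leq1$, then $D$ itself is free. Now apply Lemma \ref{lm:crit}.

(2) If $D$ is projective, then so is $D'$, by specializing $X_1$ in \eqref{eq:loc}.

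(3) Here $D'$ is projective. By \eqref{eq:loc}, $D=D^{**}$ near every point whose first coordinate is not in $Y$. This proves the first assertion. By Lemma \ref{lm:fl}, $P_\Fs/\CJ_\Fs$ has finite length. So $\Hom(P_\Fs,Z\nu^s\rtimes\sigma')=\Hom(\CJ_\Fs,Z\nu^s\rtimes\sigma')$ for $s$ outside a countable set. Since $P_\Fs$ is finitely generated and projective, the dimension of the left side is the rank of an idempotent matrix that depends continuously on $s$. It is therefore constant, and \eqref{eq:P} follows from Lemma \ref{lm:cons}(1).
\end{proof}

\begin{lem}\label{lm:Y}
Every element of $Y$ is of the form $\rho\nu^{a/2}$, with $m_a>0$ and $c_a\leq a+1$.
\end{lem}
\begin{proof}
By \eqref{eq:lead} and \eqref{eq:cost}, it suffices to consider a good summand $\rho\bt S_a$ with $m_a=1$ and $a\leq2x$, and to show that $\rho\nu^{(a-1)/2}$ is not a leading letter of $\pi$. Since $m_a=1$, it could only be a leading letter of $\pi_{\rm d}$. By (L3) this forces $a\geq2$.

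As $a-1\leq2x-1$, the summand $\rho\bt S_{a-1}$ occurs in $N_0$ exactly once. If $a\geq3$, it is accompanied by $\rho\bt S_{a-3}$ with the opposite sign. Then $m_{a-2}$ is odd, by Theorem \ref{th:ggp} and Lemma \ref{lm:sign}(2). So in all cases $\rho\bt S_{a-2}$ occurs in the parameter of $\pi_{\rm d}$, with the convention of (L3). The same two results show that its sign is opposite to that of $\rho\bt S_a$. Now (L3) gives the claim.
\end{proof}

\subsection{Sufficiency}
Suppose that $\CJ_\Fs$ is not projective. We must find $\rho$ with $k_\Fs(\rho)\geq c(\rho,\sigma_0)$. We may replace $\Fs$ by a minimal $\Fs'\leq\Fs$ for which $\CJ_{\Fs'}$ is not projective. Then Lemma \ref{lm:hull}(3) applies, and $\Fs$ has at least two letters.

Let $\sigma$ be an irreducible quotient of $P_\Fs/\CJ_\Fs$. Its leading letters lie in $Y$. By \eqref{eq:P},
\begin{equation}\label{eq:Q}
\sigma\hra Z\rtimes\sigma'\quad\Longrightarrow\quad\text{$Z$ is generic and $\sigma'$ is distinguished,}
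\end{equation}
for irreducible $Z$ and $\sigma'$, with $Z$ a representation of some $\GL_k(E)$, $k\geq1$.

Among the irreducible $Z$ with $\sigma\hra Z\rtimes\sigma_0$, choose one of minimal exponent. It is generic, so $Z\cong\Delta\times Z'\cong Z'\times\Delta$ for a segment $\Delta=[c,y]_\rho$. Then $\rho\nu^y$ is a leading letter of $\sigma$. By Lemma \ref{lm:Y}, $y=a/2$ with $m_a>0$ and $c_a\leq a+1$. We shall prove that
\begin{equation}\label{eq:goal}
|\Delta|\geq c_a.
\end{equation}
This is enough, since $k_\Fs(\rho)\geq|\Delta|$.

If $c+y\leq0$, then $|\Delta|\geq2y+1=a+1$, and we are done. So let $c+y>0$. Since $c+y$ is an integer, $y\geq1-c$. Put
$$\Delta_0=\begin{cases}\rho\nu^c&\text{if }c>0,\\ [c,1-c]_\rho&\text{if }c\leq0.\end{cases}$$
Then $e(\Delta_0)>0$, and $\Delta\hra\Delta_1\times\Delta_0$, where $\Delta_1$ is the rest of $\Delta$ (possibly empty). So
$$\sigma\hra Z'\times\Delta_1\rtimes\sigma'$$
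for an irreducible subquotient $\sigma'$ of $\Delta_0\rtimes\sigma_0$. If $\sigma'=L(\Delta_0,\sigma_0)$, then $\sigma\hra Z'\times\Delta_1\times\Delta_0^*\rtimes\sigma_0$. This contradicts the minimality of $e(Z)$. Hence $\sigma'\neq L(\Delta_0,\sigma_0)$.

\smallskip\noindent\emph{Case $c>0$.} By (L4), $\rho\cong\rho^*$, $c=x$ and $\sigma'=\sigma_0^+$. Since $\Fs$ has at least two letters, $Z'\times\Delta_1$ is not empty. So $\sigma_0^+$ is distinguished by \eqref{eq:Q}. Its only letter is $\rho\nu^x$, while $\sigma_0$ has none. Corollary \ref{cor:par} then forces $m_{2x}=0$. Thus $y>x$, and $|\Delta|=y-x+1=c_a$.

\smallskip\noindent\emph{Case $c\leq0$.} Here $e(\Delta_0)=\frac12$, and the Langlands segments of $\sigma'$ have exponents in $\frac12\BZ$. So $\sigma'$ is tempered, by \eqref{eq:exp}. Put $b=1-2c$. By (L2), $\rho\cong\rho^*$ and the parameter of $\sigma'$ is
$$N_0\oplus\rho\bt S_b\oplus\rho\bt S_{b+2}.$$
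A conjugate self-dual summand that is not good has even multiplicity. So $\rho\bt S_b$ is good for $N_0$. Hence $b\equiv2x+1\pmod2$, and $\rho\bt S_a$ is good for $M$. There are three possibilities.
\begin{itemize}
\item If $b\geq2x+1$, then $-c\geq x$ and $y>x$. So $|\Delta|\geq y+x+1\geq c_a$.
\item If $b<2x-1$, then both $\rho\bt S_b$ and $\rho\bt S_{b+2}$ occur twice in the parameter of $\sigma'$. By (L1), $\sigma'$ embeds in a representation induced from a space smaller than that of $\sigma_0$. This is impossible, since its core is $\sigma_0$.
\item If $b=2x-1$, then (L1) gives $\sigma'\hra(\rho\bt S_b)\rtimes\sigma''$. Here $\sigma''$ is tempered, with core $\sigma_0$, and its parameter is obtained from $N_0$ by replacing $\rho\bt S_{2x-1}$ by $\rho\bt S_{2x+1}$. Its only letter is $\rho\nu^x$, and it is distinguished by \eqref{eq:Q}. As before, $m_{2x}=0$. Since $y\geq1-c=x$, we get $y>x$ and $|\Delta|\geq y-x+1=c_a$.
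\end{itemize}
This proves \eqref{eq:goal}.

\subsection{Necessity}
Suppose that $\CJ_\Fs$ is projective and that $k_\Fs(\rho)\geq c_a$ for some $\rho$ and some $a$ with $m_a>0$. We derive a contradiction. By Lemma \ref{lm:hull}(2), we may assume that $\Fs$ has exactly $c_a$ letters, all in the class of $\rho$. Then $\CJ_\Fs=P_\Fs$, and \eqref{eq:P} holds for $\Fs$ and for all smaller components. So \eqref{eq:Q} holds for every irreducible quotient $\sigma$ of $\CJ_\Fs$. Put $y=a/2$ and $d=\dim\rho$.

\smallskip\noindent\emph{The first two cases of \eqref{eq:cost}.} Put $\delta=\rho\bt S_a$. In these cases $\delta\oplus\delta^*\subset M$, so $\pi\hra\delta\rtimes\pi_1$ by (L1). The letters of $\delta$ are symmetric about $\rho$. So Lemma \ref{lm:sign}(1) gives $\CE(\delta',\pi_1)=\CE(\delta',\pi)$ for all $\delta'$. By Theorem \ref{th:ggp}, $\sigma_0$ is a quotient of the Bessel module of $\pi_1$.

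The segments $\delta\nu^{1/2}=[1-y,y]_\rho$ and $\rho\nu^{-y}$ are linked. So the Langlands quotient $Z$ of $\delta\nu^{1/2}\times\rho\nu^{-y}$ is not generic, and $e(Z)=0$. Apply Proposition \ref{pp:fil} with $k=(a+1)d$.

The piece $R_k/R_{k-1}$ has exponents $\geq\frac12$, so it has neither maps to nor extensions with $Z\otimes\sigma_0$. The pieces $R_j/R_{j-1}$ with $k-d<j<k$ vanish in the Bernstein component of $Z$, since $d$ does not divide $k-j$. Hence
$$\Hom(R_k,Z\otimes\sigma_0)\cong\Hom(R_{k-d},Z\otimes\sigma_0).$$
Now $r_{k-d}(\pi)$ surjects onto $\delta\otimes\pi_1$. So there are surjections
$$R_{k-d}\twoheadrightarrow(\delta\nu^{1/2}\times\Gamma_d)\otimes\sigma_0\twoheadrightarrow(\delta\nu^{1/2}\times\rho\nu^{-y})\otimes\sigma_0\twoheadrightarrow Z\otimes\sigma_0.$$
Thus $\Hom(\CJ_\Fs,Z\rtimes\sigma_0)\neq0$, contrary to \eqref{eq:P}.

\smallskip\noindent\emph{The last two cases of \eqref{eq:cost}.} Here $y\in x+\BZ_{>0}$. Put $c=x$ if $m_{2x}=0$, and $c=-x$ otherwise. Let $\Delta=[c,y]_\rho$, so that $|\Delta|=c_a$. By \eqref{eq:P}, some irreducible subquotient $\sigma$ of $\Delta\rtimes\sigma_0$ is distinguished.

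We first show that $\sigma=L(\Delta,\sigma_0)$. The tempered part of $\sigma$ is distinguished. By Corollary \ref{cor:par}, it has an even number of letters $\rho\nu^{\pm y}$. But $\sigma$ has only one such letter. So $\sigma$ has a Langlands segment $[c',y]_\rho$. If $\sigma\neq L(\Delta,\sigma_0)$, then $c'<c$ by \eqref{eq:exp}, and $\sigma$ would have more than $|\Delta|$ letters.

Next we show that $\sigma\hra\Delta\rtimes\sigma_0$. For $i=x,x+1,\dots,y$, let $Z_i$ be the generic representation whose supercuspidal support consists of the $\rho\nu^z$ with
$$z\in\{-i,-i+1,\dots,-c\}\cup\{i+1,\dots,y\}.$$
We have $\sigma\hra Z_y\rtimes\sigma_0$, since $Z_y=\Delta^*$. Suppose that $\sigma\hra Z_i\rtimes\sigma_0$. As $-i$ is the smallest value of $z$, we have $Z_i\hra Z_i^-\times\rho\nu^{-i}$ for an irreducible $Z_i^-$.

If $i>x$, then $\rho\nu^{-i}\rtimes\sigma_0\cong\rho\nu^i\rtimes\sigma_0$ by (L4). So $\sigma\hra Z_i^-\times\rho\nu^i\rtimes\sigma_0$, and \eqref{eq:Q} gives $\sigma\hra Z_{i-1}\rtimes\sigma_0$. We thus reach $\sigma\hra Z_x\rtimes\sigma_0$. If $c=-x$, then $Z_x=\Delta$, as wanted.

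Otherwise $c=x>0$ and $m_{2x}=0$. Then $\sigma\hra Z_x^-\rtimes\sigma'$ for a constituent $\sigma'$ of $\rho\nu^x\rtimes\sigma_0$, and $\sigma'$ is distinguished by \eqref{eq:Q}. The component of $\CJ$ with the single letter $\rho$ is projective, and $\dim\Hom(\CJ,\rho\nu^x\rtimes\sigma_0)=1$ by \eqref{eq:P}. So exactly one of the two constituents is distinguished. Since $m_{2x}=0$, Theorem \ref{th:ggp}, (L4) and Lemma \ref{lm:sign} show that $\sigma_0^+$ is distinguished. Hence $\sigma'=\sigma_0^+\hra\rho\nu^x\rtimes\sigma_0$. By \eqref{eq:Q} we again get $\sigma\hra\Delta\rtimes\sigma_0$.

So the Langlands quotient of $\Delta\rtimes\sigma_0$ is also a submodule. Since it occurs only once, $\Delta\rtimes\sigma_0$ is irreducible. This contradicts (L4), and completes the proof of Theorem \ref{th:proj}.\qed

\section{Examples}\label{sec:ex}

\subsection{Irreducible parameters}
Let $M=\rho\bt S_a$ and $d=\dim\rho$, so that $\dim W\leq ad$. A tight representation that is not supercuspidal has the leading letter $\rho\nu^{a/2}$. Its parameter would contain $\rho\bt S_{a+1}$, which is too large. Let $\sigma_0$ be a distinguished supercuspidal representation of $G(W_0)$. Then $\dim W_0\geq(2x-1)d$ and $2c_a\geq a-2x+2$, so
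$$\dim W_0+2c_ad\geq(a+1)d>\dim W.$$
By Corollary \ref{cor:proj}, every $\CJ_W$ is projective. For $\ell=0$ this recovers a result of \cite{C}.

\subsection{Projectivity and the first occurrence index}
Let $\pi=\rho\rtimes\pi_1$, with $\pi_1$ supercuspidal and $\rho\not\cong\rho^*$. Then $Y=\{\rho\nu^{1/2},\rho^*\nu^{1/2}\}$, so by (L3) every tight $T$ is supercuspidal. We have $c(\rho,T)=c(\rho^*,T)=2$.

For all other $\rho'$ we have $c(\rho',T)=\infty$. Indeed, suppose that $\rho'\bt S_a\subset M$ with $a>2x$. Then $\rho'\bt S_{a-1}$ is not in the parameter of $T$. By Lemma \ref{lm:sign}(2), $\rho'\bt S_a$ and $\rho'\bt S_{a-2}$ have the same sign for $\pi_1$, contrary to (L3).

Let $\ell_0$ be the largest corank in the tower with a non-zero Bessel module. By Corollary \ref{cor:proj},
$$\text{the restriction of $\pi$ in corank $0$ is projective}\iff\ell_0<2\dim\rho.$$
This holds, for instance, whenever $\pi_1$ lives on an anisotropic space. If that space is non-zero, then $\pi$ is not of maximal derivative in the sense of \cite{C}.

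\subsection{A discrete series whose restriction is not projective}
Let $V$ and $W$ be split quadratic spaces of dimensions $5$ and $4$. Let $\pi$ be generic with $M=1\bt S_2\oplus\chi\bt S_2$, where $\chi$ is the unramified quadratic character. The trivial representation $\sigma_0$ of the trivial group is distinguished. For $\rho=1$ we have $x=0$ and $c_2=2$. The Iwahori component has two letters in the class of $\rho$. So this component of $\pi|_{G(W)}$ is indecomposable and torsion-free, but not projective.

\subsection{A submodule that is not supercuspidal}
Let $V$ be the split quadratic space of dimension $4$, so that $G(W)=\mathrm{PGL}_2(F)\times\{\pm1\}$ in corank $0$. Let $M=\chi\oplus\chi\oplus\mu\oplus\mu^{-1}$, with $\chi^2=1$ and $\mu^2\neq1$. The twist by $\chi$ of the Steinberg representation has parameter $\chi\bt S_2$ and sign $+1$. By Theorem \ref{th:ggp} and Lemma \ref{lm:sign}(2), exactly one of its two extensions to $G(W)$ is distinguished. That extension is tight, so it is a direct summand of $\pi|_{G(W)}$. Submodules of this kind were first found by Prasad in the setting of trilinear forms (\cite{P18}).

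\end{document}
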